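\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,booktabs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Ceresa and Gross--Kudla--Schoen cycles at every level]{The Ceresa and Gross--Kudla--Schoen cycles of $X_1(2,2N)$ and $X_0(N)$ at every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kerr, Li, Qiu and Yang proved that the Ceresa cycle and the Gross--Kudla--Schoen cycle of the modular curve of level $\Gamma_1(2N)\cap\Gamma(2)$ have infinite order in the Chow group when $N$ is large. We prove that they have infinite order exactly when $N\ge 8$, and that they then have infinite order even modulo algebraic equivalence. We also settle every level of $X_0(N)$. In genus at least $2$ the cycles are torsion exactly when the curve is hyperelliptic or $N\in\{54,72\}$, and otherwise they have infinite order modulo algebraic equivalence. The main tool is an invariant of $1$-cycles on $p$-adic abelian varieties, defined by residues at the nodes of a semistable model.
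\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Ceresa and Gross--Kudla--Schoen cycles}
A smooth projective complex curve $X$ with a divisor $o$ of degree one carries two homologically trivial $1$-cycles. One is the \emph{Ceresa cycle} $X_o^+-X_o^-$ on $\Jac(X)$ \cite{Ce}. The other is the \emph{Gross--Kudla--Schoen cycle} $\Delta_{GKS}(X,o)$ on $X^3$ \cite{GK,GS}. Modulo algebraic equivalence neither depends on $o$.

Let $X_N=X_1(2,2N)$ be the modular curve of level $\Gamma_1(2N)\cap\Gamma(2)$. Kerr, Li, Qiu and Yang \cite{KLQY} showed that both cycles of $X_N$ have infinite order in the Chow group if there is a weight $2$ newform on $\Gamma_0(N)$ of analytic rank one. They deduced the same for all $N$ beyond an explicit bound, which exceeds $10^{22}$. Our first theorem gives the exact range, and passes from rational to algebraic equivalence.

\begin{thm}\label{thm:XN}
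If $N\ge 8$, the Ceresa and Gross--Kudla--Schoen cycles of $X_N$ have infinite order modulo algebraic equivalence. In particular they have infinite order in the Chow groups for every base point. If $N\le 7$, both are torsion in the Chow groups for a suitable base divisor.
\end{thm}

The curve $X_N$ covers $X_0(4N)$, so most of Theorem \ref{thm:XN} follows from the next result. Put
\[
\E=\{1,2,\dots,33\}\cup\{35,36,37,39,40,41,46,47,48,49,50,54,59,71,72\}.
\]
By Ogg \cite{Ogg}, this set consists of $54$, $72$, and the levels at which $X_0(N)$ is rational, elliptic or hyperelliptic.

\begin{thm}\label{thm:X0}
If $N\notin\E$, the Ceresa and Gross--Kudla--Schoen cycles of $X_0(N)$ have infinite order modulo algebraic equivalence. If $N\in\E$, both are torsion in the Chow groups for a suitable base divisor.
\end{thm}

Infinite order passes to covers. It therefore holds also for $X_1(N)$ with $N\notin\E$, and for $X(N)$ with $N\ge8$, which covers $X_0(N^2)$.

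\subsection{A residue invariant of $1$-cycles}
Let $A$ be an abelian variety over $\overline\Q_p$, and let $\omega$ be its invariant $1$-form with values in $\Lie A$. Let $C$ be a curve mapping to $A$. Each node $e$ of a semistable model of $C$ gives an annulus, of some length $\ell_e$. On it we can write $\omega=r_e\,dx/x+dG_e$. Set
\[
I(C)=\frac12\sum_e \ell_e\; r_e\wedge\Res_e(G_e\wedge dG_e)\ \in\ \textstyle\bigwedge^3\Lie A .
\]

\begin{thm}\label{thm:I}
The linear extension of $I$ to $1$-cycles on $A$ vanishes on cycles algebraically equivalent to zero. In particular, if $I(C)\ne0$ for $A=\Jac(C)$, then the Ceresa cycle of $C$ has infinite order modulo algebraic equivalence.
\end{thm}

We prove this in Section \ref{sec:inv}. The target of $I$ is torsion-free, so one congruence suffices to prove infinite order. If $p$ is odd and divides the level once, the leading term of $I$ is a sum over supersingular points, which we study in Section \ref{sec:ss}. Section \ref{sec:q} treats the other levels by $q$-expansions. Section \ref{sec:proof} completes the proofs of Theorems \ref{thm:XN} and \ref{thm:X0}. We take the first Fourier coefficients of a few newforms from the standard tables (see \cite{LMFDB}). All other computations can be done by hand.

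\subsection{History and future directions}
Bloch \cite{Bl} proved that the Ceresa cycle of the Fermat quartic has infinite order modulo algebraic equivalence. This is the case $N=64$ of Theorem \ref{thm:X0}, and we use it.

The closest earlier work is that of Lupoian and Rawson \cite{LR}. In the Chow group, they settled $X_0(N)$ for prime $N$ and proved infinite order for all large $N$. Like \cite{KLQY}, and like Grube's work on $X_0^+(p)$ \cite{Gr}, they use the Chow--Heegner points of \cite{DRS}. These points do not descend to algebraic equivalence, and those attached to Hecke operators are torsion when $J_0(N)(\Q)$ is finite. The levels $38$, $51$ and $55$ are among those left open in \cite{LR}. Our vanishing statements for $X_7$, $X_0(54)$ and $X_0(72)$ are direct applications of the criterion of Laga and Shnidman \cite{LS}, which refines one of Qiu and Zhang \cite{QZ}.

Degeneration has been used on this problem since Ceresa. Shnidman and Sweeting \cite{SS} recently obtained a torsion invariant of $\Delta_{GKS}$ from the dual graph of a semistable model. The invariant $I$ depends on the positions of the nodes as well. Its local terms are related to Besser's double index \cite{Bes}, and Lemma \ref{lem:der} is modelled on the adjoint forms of Collino and Pirola \cite{CP}. At five levels with no toric reduction we use instead a formula of Darmon and Rotger \cite{DR}.

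We do not treat all the curves $X_1(N)$ with $N\in\E$, nor quaternionic Shimura curves, for which see Qiu's conjecture \cite{Qiu}. The latter have totally degenerate reduction at the ramified primes, so they are natural candidates for Theorem \ref{thm:I}.

\section{The two cycles and the residue invariant}\label{sec:inv}

\subsection{The two cycles}
Let $X_o^+\subset\Jac(X)$ be the image of $x\mapsto x-o$, and let $X_o^-=[-1]_*X_o^+$. For $J\subset\{1,2,3\}$, let $X_J\subset X^3$ be the diagonal in the factors $J$, times $o$ in the others. Then $\Delta_{GKS}(X,o)=\sum_{J\neq\emptyset}(-1)^{|J|+1}X_J$. We write $\kappa(X)$ for the Ceresa cycle modulo algebraic equivalence and torsion. We use three facts.
\begin{enumerate}
\item[(F1)] For $(2g-2)o$ canonical, and for either equivalence relation, one of the two cycles is torsion if and only if the other is \cite[Theorem 1.5.5]{Zh}.
\item[(F2)] If $X$ covers $X'$ and $\kappa(X')\ne0$, then $\kappa(X)\ne0$. This follows by pushing forward.
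\item[(F3)] If $\bigwedge^3H^1(X)$ has no $\mathrm{Aut}(X)$-invariants, then for $(2g-2)o$ canonical the Ceresa cycle is torsion in the Chow group \cite{LS}.
\end{enumerate}

\subsection{The residue invariant}
Fix an isomorphism $\mathbb C\simeq\overline\Q_p$, and normalize the valuation by $v(p)=1$. Let $\mathfrak a$ be a finite-dimensional vector space and $\omega$ an $\mathfrak a$-valued $1$-form on an open annulus with coordinate $x$.

\begin{defn}
Write $\omega=r\,dx/x+dG$ with $r\in\mathfrak a$, and put $\tau=\frac12\,r\wedge\Res(G\wedge dG)\in\bigwedge^3\mathfrak a$. For a holomorphic $\mathfrak a$-valued form on a smooth projective curve $C$, put $I(C)=\sum_e\ell_e\tau_e$. The sum runs over the nodes $xy=q_e$ of a semistable model, and $\ell_e=v(q_e)$.
\end{defn}

A map of annuli of degree $d$ pulls $x$ back to $cx^du$ with $|u-1|<1$. It multiplies residues by $d$ and adds $r\log u$ to $G$, a term that is killed by the wedge with $r$. So it multiplies $\tau$ by $d^2$, and it divides the length by $|d|$. Taking $d=\pm1$ shows that $\tau$ is independent of the coordinate and of the orientation.

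Blowing up a model subdivides annuli, or adds annuli that bound discs and hence have $r=0$. So $I(C)$ is independent of the model. A finite map $C'\to C$ extends to semistable models in which the preimage of the set of nodes is the set of nodes \cite{Co03}. Hence $I(C')=\deg(C'/C)\,I(C)$.

On the annulus $xy=q$, with $\omega=(r+\sum_{n\ge1} a_nx^n+\sum_{n\ge1} b_ny^n)\,dx/x$, we have
\begin{equation}\label{eq:series}
\tau=\sum_{n\ge1}\frac{q^n}{n}\,r\wedge a_n\wedge b_n .
\end{equation}
When $\omega=(f,g,h)$ is a triple of scalar forms, we write $I(f,g,h)$ for the resulting number. If $f=dF$ on the annulus $e$, then
\begin{equation}\label{eq:exact}
\tau_e=\Res_e(h)\Res_e(Fg)-\Res_e(g)\Res_e(Fh).
\end{equation}

\subsection{Invariance under algebraic equivalence}
Up to torsion, algebraic equivalence is generated by differences of fibres in families of curves $S\to T$ equipped with a map $S\to A$. Here $T$ is a smooth projective connected curve, which we may replace by a finite cover. After adding marked points, properness of $\overline{\mathcal M}_{g,n}$ lets us assume the following. The family is generically smooth and extends to a family of nodal curves $\mathcal S\to\mathcal T$. The base $\mathcal T$ is a semistable model of $T$ with smooth components, over the integers of a finite extension of $\Q_p$. The points of $T$ with singular fibre reduce to distinct smooth points.

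The form $\omega$ is closed on the surface $S$. Let $s$ be a closed point of $\mathcal T$, with tube $]s[$. Each node $e$ of $\mathcal S_s$ has an equation $xy=q_e$. Both $q_e$ and $\tau_e$ are analytic functions on $]s[$, and
\begin{equation}\label{eq:family}
I(S_t)=\sum_e v(q_e(t))\,\tau_e(t),\qquad t\in\,]s[ .
\end{equation}
For a singular fibre, the left side means $I$ of the normalization. The terms with $q_e(t)=0$ are then omitted; for these $\tau_e(t)=0$ by \eqref{eq:series}.

We compute in the commutative algebra $\bigoplus_k\Omega^k\otimes\bigwedge^k\Lie A$.

\begin{lem}\label{lem:der}
If $S_t$ is smooth, then $\sum_ev(q_e(t))\,d\tau_e(t)=0$.
\end{lem}

\begin{proof}
Let $z$ be a parameter at $t$. Write $\omega^2=2\,dz\wedge\alpha$, where $\alpha$ is a holomorphic form on the fibres. On the annuli near $t$ we have $\omega=r_e\,dx/x+\lambda(z)\,dz+dG$, with $r_e$ constant. Therefore
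\[
\partial_z\tau_e=r_e\wedge\Res(\partial_zG\wedge dG)=\Res_e\omega\wedge\Res_e\alpha .
\]
Let $\mathsf N$ be the monodromy operator that $p$-adic Hodge theory puts on de Rham cohomology. It is functorial, and it is a derivation for the cup product. By Coleman and Iovita \cite{CI}, the sum $\sum_e\ell_e\Res_e\omega\wedge\Res_e\alpha$ is a non-zero constant times the cup product $\mathsf N\omega\cup\alpha$ on $S_t$.

On a resolution $\tilde S$ of $S$ we have $\omega^3=0$, so $\mathsf N\omega\cup\omega^2=0$ in $H^1(\tilde S,\Omega^2)\otimes\bigwedge^3\Lie A$. Restricting this class to $S_t$ gives $\mathsf N\omega\cup\alpha=0$.
\end{proof}

\begin{lem}\label{lem:wind}
Let $z$ be a coordinate on an open annulus in $]s[$ over which the fibres are smooth. Write $q_e=c_ez^{m_e}u_e$ with $|u_e-1|<1$. Then $\sum_em_e\tau_e=0$ on this annulus.
\end{lem}

\begin{proof}
After rescaling $z$, it suffices to prove this on the circle $|z|=1$. Absorb $u_e$ into $y$. On the family of annuli $e$, write $\omega=\delta_e+dG_e$, where $\delta_e$ is a combination of $dx/x$ and $dz/z$ with constant coefficients.

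For a component $\nu$ of $\mathcal S_s$, let $U_\nu$ be the complement of the nodes in $\nu$. Let $W_\nu$ be the dagger affinoid of points over the circle that reduce into $U_\nu$. It is a smooth lift of $U_\nu\times\mathbb G_m$. By \cite[Theorem 2.4.4]{vdP} it is the product of a lift of $U_\nu$ with the circle. The K\"unneth formula gives
\[
\omega=\gamma_\nu+dH_\nu,\qquad \gamma_\nu=\beta_\nu+h_\nu\,dz/z,
\]
where $h_\nu$ is constant and $\beta_\nu$ comes from the first factor.

Consider the end $|x|\to1$ at which $W_\nu$ meets $e$. Let $\xi$ be a parameter of the first factor there. Then $x=\xi u$ with $\log u$ analytic, and $\beta_\nu=\rho+dB(\xi)$ with $\rho=r_e\,d\xi/\xi$. Put $\delta'=\rho+h_\nu\,dz/z$. Then $\delta_e=\delta'+r_e\,d\log u$, and we can normalize $B$ so that $B+H_\nu=r_e\log u+G_e$. If $\nu'$ is the component at the other end of $e$, then $xy=c_ez^{m_e}$ gives
\begin{equation}\label{eq:h}
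h_{\nu'}-h_\nu=m_er_e .
\end{equation}

For a closed form $\alpha$ and a function $H$, define
\[
\Xi_k(\alpha,H)=(k+1)\int_0^1H\,(\alpha+\lambda\,dH)^k\,d\lambda .
\]
Modulo exact forms, $\Xi_k(\alpha,H+H')\equiv\Xi_k(\alpha,H)+\Xi_k(\alpha+dH,H')$. This is Stokes' formula on the triangle with vertices $0,H,H+H'$, because $H\wedge dH'-H'\wedge dH=d(H\wedge H')$. So at each end
\begin{equation}\label{eq:trans}
\Xi_k(\delta',B)+\Xi_k(\gamma_\nu,H_\nu)\equiv\Xi_k(\delta',r_e\log u)+\Xi_k(\delta_e,G_e).
\end{equation}

Take $k=1$, restrict to a fibre, and sum the residues over the ends of $\nu$. The second term contributes $0$ by the residue theorem. The third vanishes because $r_e\wedge r_e=0$. Hence
\[
J_\nu:=\sum_{\text{ends of }\nu}\Res\Xi_1(\rho,B)=\sum_{\text{ends of }\nu}\Res\Xi_1(\delta_e,G_e).
\]

Now take $k=2$, and sum the double residues in $x$ and $z$ over all ends of all components. The second term again contributes $0$. The third vanishes because its factors take values in the span of $r_e$ and $h_\nu$. The fourth cancels between the two ends of $e$. The first equals $3\,\Xi_1(\rho,B)\,h_\nu\,dz/z$. Thus $\sum_\nu J_\nu\wedge h_\nu=0$. By \eqref{eq:h}, this says
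\[
0=\sum_em_e\Res\bigl(G_e\wedge(2r_e\,dx/x+dG_e)\bigr)\wedge r_e=2\sum_em_e\tau_e .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}]
Let $Z$ be a component of the special fibre of $\mathcal T$, with valuation $v_Z$ extending $v$. For $s\in Z$, put $\Phi_Z=\sum_ev_Z(q_e)\tau_e$ on $]s[$. Only the nodes that persist along $Z$ contribute. Their equations exist \'etale locally along $Z$, and $\tau_e$ does not depend on the equation. So by \eqref{eq:series}, $\Phi_Z$ is one analytic function on the connected tube of $Z$. Lemma \ref{lem:der}, applied at a general $s$, shows that it is constant.

For any $s\in Z$, choose a coordinate $z$ on $]s[$ that reduces to a parameter of $Z$ at $s$. If there is a singular fibre over $]s[$, take it to lie over $z=0$. For $z\neq0$ we have $v(q_e)=v_Z(q_e)+m_ev(z)$. So \eqref{eq:family} and Lemma \ref{lem:wind} give
\[
I(S_t)=\Phi_Z+v(z)\sum_e m_e\tau_e=\Phi_Z .
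\]
At $z=0$ the terms with $m_e>0$ have $\tau_e=0$, and again $I(S_t)=\Phi_Z$. The special fibre of $\mathcal T$ is connected, so $I(S_t)$ is independent of $t$.

Finally, $[-1]$ acts on $\bigwedge^3\Lie A$ by $-1$. So $I$ takes the value $2I(C)$ on the Ceresa cycle.
\end{proof}

\section{Supersingular points on $X_0(Mp)$}\label{sec:ss}

Let $p$ be an odd prime not dividing $M$, and let $N=Mp$. Write $g(M)$ for the genus of $X_0(M)$. Over $W(\overline\F_p)$, the curve $X_0(N)$ has a semistable model whose special fibre consists of two copies of $X_0(M)$ \cite[VI.6.9]{DeRa}. They are glued by Frobenius at the $n$ supersingular points, so $g(N)=2g(M)+n-1$. The $i$th node has equation $xy=q_i$, and $v(q_i)$ is half the number of automorphisms of the point. Call the point \emph{elliptic} if $v(q_i)>1$.

Let $c_i$ be the reduction of $q_i/p$. It vanishes exactly at the elliptic points. For three integral forms, \eqref{eq:series} gives
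\begin{equation}\label{eq:lead}
I\equiv p\sum_i c_i\det(r_i,a_i,b_i)\pmod{p^2}.
\end{equation}
Here the reductions of the forms are $(r_i+a_ix+\cdots)\,dx/x$ and $-(r_i+b_iy+\cdots)\,dy/y$ on the two branches. Every regular differential on the special fibre lifts. So $\kappa(X_0(N))\neq0$ as soon as the sum in \eqref{eq:lead} is non-zero for three such differentials.

\subsection{Components of positive genus}

\begin{prop}\label{prop:pos}
We have $\kappa(X_0(N))\ne0$ if $g(M)\ge2$. The same holds if $g(M)=1$ and either $n\geq 5$ or some supersingular point is elliptic.
\end{prop}

\begin{proof}
Take a holomorphic form $f$ on the first component, a holomorphic form $h$ on the second, and a form with residues $1,-1$ at the nodes $1,2$ and no others. Up to sign, the sum in \eqref{eq:lead} is
\begin{equation}\label{eq:two}
c_1a_1(f)b_1(h)-c_2a_2(f)b_2(h).
\end{equation}
If $g(M)\ge2$, or if node $1$ is elliptic, we can choose $f\neq0$ with $c_1a_1(f)=0$. As a modular form, $f$ vanishes at the elliptic points. It is not divisible by the Hasse invariant, since there are no cusp forms of weight $3-p$. So we can choose node $2$ with $c_2a_2(f)\ne0$, and then $h$ with $b_2(h)\ne0$.

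Now let $g(M)=1$ and $n\geq5$, with no elliptic point. Normalize the local parameters by invariant differentials. By \eqref{eq:two} we may assume that all $c_i$ are equal. Write the second component as $Y^2=\text{cubic}(X)$, with a node at the origin $O$. There are at least four other nodes, and at most three points with $Y=0$. So two of these nodes, $P$ and $Q$, have $Y_P+Y_Q\ne0$.

Take the form $f$ together with the forms with residue divisors $P-O$ and $Q-O$. On the second component we may take these to be $\frac{Y+Y_P}{X-X_P}\frac{dX}{2Y}$ and $\frac{Y+Y_Q}{X-X_Q}\frac{dX}{2Y}$. Then $O$ contributes $0$, and $P$ and $Q$ contribute equally. The sum is a non-zero multiple of $2(Y_P+Y_Q)/(X_P-X_Q)$.
\end{proof}

\subsection{Components of genus zero}
Suppose $g(M)=0$. Let $t$ be a coordinate on $X_0(M)$ over $\Z_p$ with its pole at a cusp, and let $t'=t\circ w_p$. The nodes are the points $(t_i,t_i')$ with $t_i'=t_i^p$. We normalize $c_i$ by the parameters $t-t_i$ and $t'-t'_i$. Put
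\[
d_{ij}=(t_i-t_j)(t_i'-t_j'),\qquad v_i=(1,t_i,t_i',t_it_i').
\]
Then $d_{ij}=\langle v_i,v_j\rangle$ for a non-degenerate symmetric form on $\overline\F_p^{\,4}$. The $v_i$ are isotropic and pairwise non-orthogonal, so any three span a non-degenerate plane in $\PP^3$. Four of them are coplanar exactly when the cross-ratio of the four $t_i$ lies in $\F_p$. For a set $Q$ of four nodes, put
\[
\Sigma(Q)=\sum_{i\in Q}c_i\Big/\prod_{j\in Q\setminus\{i\}}d_{ij}.
\]

\begin{lem}\label{lem:four}
If $Q$ is not coplanar and $\Sigma(Q)\ne0$, then $\kappa(X_0(N))\ne0$.
\end{lem}

\begin{proof}
M\"obius changes of $t$ and $t'$ multiply $\Sigma(Q)$ by a non-zero factor. If the fourth node is moved to $(\infty,\infty)$, with parameters $1/t$ and $1/t'$, the sum becomes $c_4+\sum_{i\le3}c_i/(d_{ij}d_{ik})$, where $\{i,j,k\}=\{1,2,3\}$.

Apply \eqref{eq:lead} to the three forms $\bigl(dt/(t-t_i),\,-dt'/(t'-t_i')\bigr)$. Put $D=\det(1,t_i,t_i')_{i\le3}$, which is non-zero. The determinant in \eqref{eq:lead} is $-D/(d_{ij}d_{ik})$ at node $i\le3$. It is $-D$ at node $4$, and $0$ at the other nodes.
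\end{proof}

\begin{lem}\label{lem:config}
Suppose that $p\ge5$, that the $v_i$ span $\PP^3$, that at most two $c_i$ vanish, and that $\Sigma(Q)=0$ for every non-coplanar $Q$.
\begin{enumerate}
\item[(a)] Among six spanning nodes no five are coplanar. They can be numbered so that $c_1c_2c_3c_4\neq0$, the sets $\{1,2,5,6\}$ and $\{3,4,5,6\}$ are coplanar, and a M\"obius involution fixes $t_5,t_6$ and exchanges $t_1\leftrightarrow t_2$, $t_3\leftrightarrow t_4$.
\item[(b)] We have $n\le6$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) With all indices among the six nodes, put
\[
\gamma_i=c_i\Big/\prod_{j\ne i}d_{ij},\qquad B(v,w)=\sum_i\gamma_i\langle v_i,v\rangle\langle v_i,w\rangle .
\]
The form $B$ has trace zero. It is non-zero, because six spanning points with no three collinear impose independent conditions on quadrics. Call a pair \emph{special} if the other four points are coplanar. The hypothesis says that $B(v_l,v_m)=0$ for every pair $\{l,m\}$ that is not special.

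Suppose five points are coplanar. Then $B$ vanishes on their plane. The projection of the sixth point to that plane is not isotropic, so the trace of $B$ on the plane gives $\gamma_6=0$. Then $B=0$, a contradiction.

So the special pairs are disjoint. For each special pair $a$, let $\pi_a=0$ be the plane of the other four points. Comparing the values $B(v_l,v_m)$ for $l\neq m$ gives $B=\sum_a\lambda_a\pi_a^2$. Each $\pi_a^2$ has non-zero trace, so at least two $\lambda_a$ are non-zero.

Suppose the special pairs are exactly $\{1,2\}$ and $\{3,4\}$. Move the nodes $5,6$ to $(0,0)$ and $(\infty,\infty)$. Then $(t_1,t_1')$ and $(t_2,t_2')$ lie on one line through the origin, and the other pair lies on a different one. The radical of $B$ is spanned by $v_5$ and $v_6$. The two middle coordinates of the equations $B(v_6,\cdot)=B(v_5,\cdot)=0$ give
\[
\gamma_1t_1+\gamma_2t_2=\gamma_1t_1^3+\gamma_2t_2^3=0 .
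\]
If $\gamma_1=\gamma_2=0$, then $B$ has rank at most one on $\{v_5,v_6\}^\perp$, which is false. Hence $t_2=-t_1$ and $\gamma_1=\gamma_2\ne0$. The same applies to the pair $\{3,4\}$.

Suppose there are three special pairs. Their three lines meet pairwise and are not coplanar, so they pass through one point $z$. Rescale so that the pairs are $z\pm u_a$, and so that $g_{ab}=\langle u_a,u_b\rangle$ has $g_{aa}=1$. Then $z\perp u_a$, and $g_{ab}\neq\pm1$ for $a\neq b$. From $B(z,\cdot)=0$, the two points of the pair $a$ have a common weight $\mu_a$, and $\sum\mu_a=0$. The equation $B(u_a,u_b)=0$ now reads $\mu_c(g_{ac}g_{bc}-g_{ab})=0$. We may assume $\mu_1\mu_2\ne0$, and then $g_{13}=g_{23}=0$. So the map that fixes $z,u_3$ and negates $u_1,u_2$ is an isometry of determinant $1$. It induces the required involution.

(b) Otherwise choose seven spanning nodes. By (a), no five are coplanar. Call a triple a \emph{block} if the other four nodes are coplanar. Two blocks share at most one node, so there are at most seven blocks.

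Omit a node $m$ and apply (a). We get two blocks $\{m,a,b\}$ and $\{m,c,d\}$, which we call \emph{marked by $m$}. The complement of the first consists of two harmonically conjugate pairs, one of which is $\{c,d\}$. The same holds for the second block and $\{a,b\}$.

As $p\ge5$, a quadruple splits into harmonic pairs in at most one way. If a block were marked by all three of its nodes, two different blocks would therefore share one of these pairs. So each block is marked at most twice. There are $14$ marks, so there are seven blocks, and they form a Fano plane. The blocks are the collinear triples of the Gale dual configuration in $\PP^2$. A Fano plane exists there only in characteristic $2$.
\end{proof}

We now compute the $c_i$; compare de Shalit \cite{dS} for $M=1$. Let $S(t)$ be the monic polynomial whose roots are the non-elliptic supersingular points. Let $R(t)=\prod_s(t-s)^{e_s}$, where $s$ runs over the finite cusps and the elliptic points of $X_0(M)$. Put $e_s=p-1$ at a cusp. At an elliptic point of order $k$, put $e_s=(k-1)(p-1)/k$, diminished by $2/k$ if $s$ is supersingular. We assume that these orders are prime to $p$.

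\begin{lem}\label{lem:c}
The form $R\,dt/S^2$ has no residue at the roots $t_i$ of $S$. Up to a common non-zero factor, $c_i=R(t_i)/S'(t_i)^2$.
\end{lem}

\begin{proof}
Kronecker's congruence gives $(t-t'^p)(t'-t^p)=p\Psi(t,t')$, so $c_i=\Psi(t_i,t'_i)$. On the first component, $(t'-t^p)/p$ therefore reduces to a function with a simple pole of residue $c_i$ at $t_i$. Let $\theta=q\,d/dq$. On this component $t'=t(q^p)$, so $p^{-1}dt'\equiv(\theta t)^{p-1}dt$. Hence $(\theta t)^{p-1}$ is a rational function of $t$ modulo $p$, with polar part $-c_i/(t-t_i)^2$ at $t_i$.

This function is the $(p-1)$st power of the weight $2$ form $\theta t$, divided by the square of the Hasse invariant. So it has the same divisor as $R/S^2$.
\end{proof}

\begin{prop}\label{prop:zero}
We have $\kappa(X_0(N))\ne0$ if $N\geq67$ is a prime other than $71$, or if
\[
N\in\{58,62,74,80,82,91,92,94,99,117,118,142,175\}.
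\]
\end{prop}

\begin{proof}
Let $p$ be the largest prime factor of $N$. Then $g(M)=0$, and $X_0(M)$ has at most two elliptic points. We have $n\ge7$, except that $n=6$ for $N=67,73$. If the nodes do not span, then $t_i'=\sigma(t_i)$ for a M\"obius map $\sigma$.

Let $N=p$ and $t=j$. We claim that a M\"obius map $\sigma$ permuting the roots of $S$ is trivial. Put $\varphi=R\,dj/S^2$. By Lemma \ref{lem:c}, the form $d\log(\sigma^*\varphi/\varphi)$ vanishes at the $\lfloor p/12\rfloor\ge5$ roots of $S$. It has at most six poles, all simple, so it is zero. Hence $\sigma$ preserves the divisor of $\varphi$ with multiplicities taken modulo $p$. The multiplicity is $-1$ at $\infty$, it is $-\frac23$ or $-\frac43$ at $0$, and it is $-\frac12$ or $-\frac32$ at $1728$. These are distinct, so $\sigma=1$.

If the nodes did not span, all $t_i$ would thus lie in $\F_p$. Then $w_p$ would act by $-1$ on differentials, and $X_0(p)$ would be hyperelliptic. So the nodes span, and we conclude by Lemmas \ref{lem:four} and \ref{lem:config}. For $n=6$, the claim excludes the involution in part (a).

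Let $N$ be composite, and suppose the nodes do not span. Identify the two components by $\sigma$. An Atkin--Lehner involution $w$ then acts on differentials as $\pm$ a M\"obius map of order at most $2$ acts on $H^0(\PP^1,\Omega(\sum t_i))$. So its trace is $0$, $\pm1$ or $\pm g(N)$, and this holds also in characteristic zero. As $X_0(N)$ is not hyperelliptic, $w$ has at most four fixed points.

But $w_N$ has at least $h(-4N)$ fixed points, and $h(-4N)\ge6$ on our list unless $N=58,82,142$. In those three cases $w_p$ has at least $h(-4p)\ge6$ fixed points. So the nodes span, and we conclude as before.
\end{proof}

\subsection{Small genus}
We use the following coordinates. For $M=1$ take $t=j$. For $M=4$ take Legendre's $\lambda$, and for $M=8$ take $\sqrt\lambda$. For $M=2,5,6,9,13$, in this order, take $t$ so that $j$ (of an isogenous curve when $M=9$) equals
\begin{gather*}
\frac{(t+16)^3}{t},\qquad \frac{(t^2+10t+5)^3}{t},\qquad \frac{(t-2)^3(t^3-6t^2-12t-8)^3}{t^3(t+1)^2(t-8)},\\
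\frac{27t^3(t^3+8)^3}{(t^3-1)^3},\qquad \frac{(t^2+5t+13)(t^4+7t^3+20t^2+19t+1)^3}{t}.
\end{gather*}

We also need the curve $X^*$ of level $\Gamma_1(8)\cap\Gamma_0(3)$. Lemmas \ref{lem:four} and \ref{lem:c} hold for it with $X_1(8)$ in place of $X_0(M)$. The only change is a diamond operator applied to $t'^p$ in Kronecker's congruence. We take $t=2d-1$, where the Tate normal form has $b=(2d-1)(d-1)$ and $c=b/d$.

\begin{prop}\label{prop:table}
We have $\kappa\ne0$ for $X^*$ and for the curves $X_0(N)$ in the table below.
\end{prop}

\begin{proof}
The table gives a set $Q$ of four supersingular values of $t$ whose cross-ratio is not in $\F_p$. It also gives $\Sigma(Q)\in\F_p$, computed with $c_i=R(t_i)/S'(t_i)^2$ at the roots of $S$ and $c_i=0$ at the elliptic points. Here $\mathrm i^2=-1$, and $\xi$ is a root of the last factor of $S$, with $\xi=1+\sqrt3$ for $N=63$.
\begin{center}\footnotesize
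\begin{tabular}{ccllll}
\toprule
$N$&$p$&$R$&$S$&$Q$&$\Sigma$\\ \midrule
34&17&$t^{16}(t-4)^8$&$(t^2-1)(t^2-4t-1)$&all four&15\\
38&19&$t^{18}(t+7)^8$&$(t+1)(t-8)(t^2+9t+11)$&$-7,-1,8,\xi$&16\\
42&7&$(t^3-t)^6$&$(t^2+1)(t^2-t-1)(t^2+3t-1)$&$\pm \mathrm i,4+2\mathrm i,2+3\mathrm i$&4\\
43&43&$t^{28}(t-8)^{20}$&$(t+2)(t^2+19t+16)$&all four&4\\
44&11&$(t^2-t)^{10}$&$(t+1)(t-2)(t-6)(t^2-t+1)$&$-1,2,6,\xi$&8\\
45&5&$(t^3-1)^4$&$t(t^3-2)$&all four&4\\
52&13&$(t^2-t)^{12}$&$(t^2+4t+9)(t^2+7t+1)(t^2-t+3)$&$\xi,1-\xi,9\xi,9\xi+5$&10\\
53&53&$t^{34}(t-32)^{26}$&$(t+3)(t+7)(t^2-3t+39)$&$0,-3,-7,\xi$&8\\
55&11&$t^{10}(t^2+4)^4$&$(t^2-4)(t-3)(t-5)$&$2,3,\pm2\mathrm i$&2\\
56&7&$(t^3-t)^6$&$(t^2-2)(t^2-4)(t^2+1)$&$\pm2,3,\mathrm i$&4\\
61&61&$t^{40}(t-20)^{30}$&$(t-9)(t-41)(t-50)(t^2+38t+24)$&$9,41,50,\xi$&16\\
63&7&$(t^3-1)^6$&$t^6+t^3-1$&$\xi,2\xi,4\xi,\xi^7$&2\\
65&5&$t^4(t^2+3)^2(t^2+t+3)^2$&$(t^2+2)(t^2+2t+3)$&$\sqrt2,\pm2\sqrt2,2\sqrt2-1$&1\\
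$X^*$&3&$(t^5-t)^2$&$t^4-t^2-1$&all four&2\\
\bottomrule
\end{tabular}
\end{center}
No entry of the last column vanishes, so Lemma \ref{lem:four} applies.
\end{proof}

\section{Primitives of modular forms}\label{sec:q}

In this section $p$ is any prime. We identify a weight $2$ form $f=\sum a_nq^n$ with $f\,dq/q$, and write $U,V$ for the usual operators at $p$. The symbol $f_N$ denotes the newform on $\Gamma_0(N)$ when there is only one.

Let $W$ be the component of the ordinary locus through $\infty$, as a dagger space. The Frobenius lift $\phi\colon q\mapsto q^p$ acts on differentials by $\phi^*=pV$ and $\phi_*=U$. So $U$ is invertible on $H^1_\dR(W)$ \cite{Co96}. It kills $(1-VU)f$, and therefore
\[
F=\sum_{p\nmid n}\frac{a_n}{n}q^n
\]
is an overconvergent function. Given a second form $g$, we write $Fg=\sum s(n)q^n$. If $f$ and $g$ have integral expansions, the residues of $Fg$ on the supersingular annuli reduce to the residues of its reduction.

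A mod $p$ cusp form of weight $2+m(p-1)$ is a differential with poles of order at most $m$ at the supersingular points. On such differentials $U$ is the Cartier operator. If the poles have order at most $p^k$, then applying $U^k$ leaves at most simple poles. If moreover there are no residues, the result is holomorphic, and so it is zero on a curve of genus $0$.

\subsection{The curve $X_1(20)$}

\begin{prop}\label{prop:20}
We have $\kappa(X_1(20))\ne0$.
\end{prop}

\begin{proof}
Take $p=5$. The semistable model has two Igusa components, joined by two annuli of equal length over the supersingular points of $X_0(4)$ \cite{DeRa}. Let $\psi$ be the Teichm\"uller character of $\Z[\mathrm i]$ at our prime above $5$. Let $g=\frac14\sum_\alpha\alpha\bar\psi(\alpha)q^{\alpha\bar\alpha}$, a newform of level $20$, and let $f$ be its complex conjugate.

The diamond operators at $5$ preserve each annulus and act non-trivially on $f$ and $g$. So these forms have no residues. Let $\rho_x=\Res_x(g\int f)$ on the annulus $x$. By \eqref{eq:exact}, $I(f,g,f_{20})$ is a non-zero multiple of $\rho_1-\rho_2$. We have $dF=f-\frac15a_5(f)\phi^*f$ and $a_5(f)a_5(g)=5$. So the projection formula gives $\Res_x(Fg)=\rho_x-\rho_{\phi(x)}$. It suffices to show that $Fg$ has a non-zero residue.

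Let $\Theta=\frac14\sum\alpha^4q^{\alpha\bar\alpha}=\sum b_nq^n$, of weight $5$ and level $4$. Modulo our prime, $g\equiv\Theta$ and $f\equiv\theta\Theta$. So $Fg\equiv\Theta\cdot\theta^4\Theta$, which has weight $34$ and poles of order at most $8$ on the rational curve $X_0(4)$. Finally $s(25)\equiv2(b_8b_{17}+b_9b_{16})\equiv1$.
\end{proof}

\subsection{Levels divisible by $p^2$}
Let $X'=X_0(M)$ with $p\nmid M$, or let $X'=X_1(9)$ and $p=2$. Let $Y$ be obtained from $X'$ by adding full level $p$. The substitution $z\mapsto z/p$ identifies the forms having level $\Gamma_0(p^2)$ at $p$ with the forms on $Y$ fixed by the diagonal torus of $\SL_2(\F_p)$. It carries $w_{p^2}$ to the Weyl element. Let $X$ be the quotient of $Y$ by this torus.

The curve $Y$ has a semistable model with one Igusa component for each $P\in\PP^1(\F_p)$, and one further component for each supersingular point $x$ of $X'$. It is obtained by blowing up the crossings in the model of \cite[Chapter 13]{KM} and extending scalars; see \cite{EP}. There is one annulus for each pair $(P,x)$, of a length $\ell_x$ independent of $P$. The stabilizer of the component $P$ is a Borel subgroup. Its unipotent radical $N_P$ acts trivially on the component, and hence on the de Rham cohomology of its tube.

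Suppose $f$ generates a cuspidal representation of $\SL_2(\F_p)$. Then its trace under $N_P$ is zero. So on the tube of $P$ it has a unique primitive $F_P$ of trace zero, and $F_\infty=F$. Put $R_{P,x}(f,g)=\Res_{P,x}(F_Pg)$. By \eqref{eq:exact},
\begin{equation}\label{eq:Y}
I(f,g,h)=\sum_{P,x}\ell_x\bigl(\Res_{P,x}(h)\,R_{P,x}(f,g)-\Res_{P,x}(g)\,R_{P,x}(f,h)\bigr).
\end{equation}

\begin{lem}\label{lem:square}
Let $f,g$ be forms on $X$, with $f$ cuspidal in this sense. Then $\kappa(X)\ne0$ in each of the following cases.
\begin{enumerate}
\item[(a)] The form $g$ has no residues, $f$ and $g$ have opposite signs under the Weyl element, and $Fg$ has a non-zero residue.
\item[(b)] The form $g$ has level $\Gamma_0(p)$ at $p$. For $w$ the Weyl element or the Fricke involution, $w^*f=-f$ and $\sum_x\ell_x\Res_{\infty,x}(w^*g)\Res_{\infty,x}(Fg)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The sums of $R_{P,x}(f,g)$ over $x$ vanish by the residue theorem. The sums over $P$ vanish because the Weyl element changes their sign. So $R(f,g)$ is a non-zero harmonic cochain on the dual graph. Every harmonic cochain is the residue cochain of a holomorphic form, and the pairing weighted by lengths is non-degenerate on them. So $I(f,g,h)\ne0$ for some $h$ on $Y$. Averaging over the torus gives such an $h$ on $X$.

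(b) Put $h=w^*g$. Applying $w$ shows that the two halves of \eqref{eq:Y} are equal. The sum $\sum_PR_{P,x}$ is an $\SL_2(\F_p)$-invariant pairing. It vanishes on $(f,g)$, because $g$ is fixed by a Borel subgroup. The form $h$ is fixed by the stabilizer of $\infty$, so $\Res_{P,x}h=-p^{-1}\Res_{\infty,x}h$ for $P\ne\infty$. Hence $I(f,g,h)$ is $2(1+1/p)$ times the sum in the statement.
\end{proof}

For $p\geq5$ we obtain suitable forms from Serre's correspondence \cite{Se}.

\begin{lem}\label{lem:lift}
Let $p\geq 5$, and let $E$ be a normalized mod $p$ eigenform on $\Gamma_0(M)$ of weight $2\le k\le p-3$. Suppose that $k+(a-1)(p+1)=(p-1)j$ for integers $a\ge1$ and $j$. Then $\theta^aE$ is the reduction of an eigenform in $S_2(\Gamma_0(Mp^2))$ that is supercuspidal at $p$ and has $w_{p^2}$-sign $(-1)^{j+1}$.
\end{lem}

\begin{proof}
As $k<p-1$, the restriction of $E$ to the supersingular points is non-zero. By \cite{Se}, it is a mod $p$ automorphic form on the definite quaternion algebra ramified at $p$. It has Hecke eigenvalues $\ell a_\ell(E)$ and weight $k$ for $\F_{p^2}^\times$. Twisting $a-1$ times by the norm gives eigenvalues $\ell^aa_\ell(E)$ and weight $(p-1)j$.

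Let $\psi$ be the Teichm\"uller lift of this character of $\F_{p^2}^\times/\F_p^\times$. We have $\psi^2\ne1$, since $2j\equiv-k\pmod{p+1}$. The unit groups have order prime to $p$, so the Deligne--Serre lemma lifts the eigenvalues to a form of type $\psi$ in characteristic zero. Its Jacquet--Langlands transfer has at $p$ the depth zero supercuspidal representation attached to $\psi$. This has conductor $p^2$ and sign $-\psi(\delta)=(-1)^{j+1}$, where $\delta^{p-1}=-1$.
\end{proof}

\begin{prop}\label{prop:square}
We have $\kappa\ne0$ for $X_9$. The same holds for $X_0(N)$ if $N\in\{75,98,100,108,144\}$, or if $N=p^2$ with $p\ge11$ and $p\ne13,43$.
\end{prop}

\begin{proof}
\emph{Levels $p^2$, $98$ and $100$.} Here $X'$ has genus $0$. Take Eisenstein eigenforms $E,E'$ of level $M$ and weights $k+k'=p-1$. Put $a=(p+1-k)/2$ and $a'=p+1-a$. Lemma \ref{lem:lift} gives $f\equiv\theta^aE$ and $g\equiv\theta^{a'}E'$. They have opposite signs, because $j+j'=p+2$. Integration by parts shows that, modulo exact forms,
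\[
Fg\equiv\pm E'\,\theta E\equiv\pm B,\qquad B=kE\,\theta E'-k'E'\,\theta E .
\]
The bracket $B$ is a cusp form of weight $p+1$, so it has at most simple poles. If $B\not\equiv0$, it has a non-zero residue, and Lemma \ref{lem:square}(a) applies.

For $N=p^2$, take $E=\frac1{240}+q+9q^2+\cdots$ of weight $4$ and $E'\equiv c+q+\frac{33}{32}q^2+\cdots$ of weight $p-5$. The coefficient of $q$ in $B$ is $\frac1{60}+5c$. If it vanishes, the coefficient of $q^2$ is $13\cdot43/64\neq0$.

Let $E_2^*=\frac1{24}+q+\cdots$ be the series of weight $2$ and level $2$. For $N=98$ take the same $E$ and $E'=E_2^*$. For $N=100$ take $E=E_2^*$ and $E'=\sum_{n\text{ odd}}\sigma_1(n)q^n$. The coefficient of $q$ in $B$ is $9/40$ modulo $7$ in the first case, and $1/12$ modulo $5$ in the second.

\emph{Level $108$, with $p=2$.} Take $f=f_{36}=\eta(6z)^4$ and $g=f_{27}(z)+4f_{27}(4z)$, which have opposite signs. Then $Fg\equiv\eta(3z)^8f_{27}$ has weight $6$, and $s(8)$ is odd. So $U^2(Fg)$ is not a multiple of $f_{27}=q-2q^4-q^7+\cdots$ modulo $2$, and hence is not holomorphic. Lemma \ref{lem:square}(a) applies.

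In the three remaining cases $X'$ has genus $0$, and we use Lemma \ref{lem:square}(b).

\emph{Level $75$, with $p=5$.} Let $E=\frac1{12}+q+3q^2+q^3+7q^4+\cdots$, of weight $2$ and level $3$. Let $f$ lift $\theta^2E$; its sign is $-1$. Let $g=f_{15}=q-q^2-q^3-q^4+\cdots$. The reduction of $Fg$ has poles of order at most $3$, and $s(5)\equiv3$. So it has a non-zero residue. There are two supersingular points, so both residue vectors in the lemma are non-zero multiples of $(1,-1)$.

\emph{Level $144$, with $p=3$.} Let $f=q+4q^7+2q^{13}-8q^{19}-5q^{25}+\cdots$ be the twist of $f_{36}$ by $\chi_{-4}$. Its Fricke sign is $-1$. Let $g=f_{24}(2z)$, where $f_{24}=q-q^3-2q^5+q^9+4q^{11}-2q^{13}+\cdots$. On $Y$, the form $w^*g$ is a multiple of $f_{24}$.

The form $Fg$ is odd under $z\mapsto z+\frac12$, so it has the same residues as some $\alpha f_{24}+\beta f_{48}$. Since $F$ is congruent to a twist of $\eta(2z)^{12}$, the reduction of $Fg$ has poles of order at most $4$. So $U^2(Fg)\equiv\alpha f_{24}+\beta f_{48}$. We find $\alpha+\beta\equiv s(9)\equiv1$ and $\beta-\alpha\equiv s(27)\equiv-1$. Hence $\alpha\neq0$. The residue vectors of $f_{24}$ and $f_{48}$ are multiples of rational vectors. They are orthogonal, as Frobenius acts on them by opposite signs. So the sum in the lemma is non-zero.

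\emph{The curve $X_9=Y$, with $p=2$ and $X'=X_1(9)$.} Let $\zeta$ be a primitive sixth root of unity. Take the newforms of levels $36$ and $18$,
\begin{align*}
f&=q+(1-2\zeta)q^3+(3\zeta-3)q^5+\zeta q^7+\cdots,\\
g&=q-\zeta q^2+(\zeta-2)q^3+(\zeta-1)q^4+(1+\zeta)q^6-2\zeta q^7+\cdots,
\end{align*}
which have the same cubic character $\chi$. The group $\SL_2(\F_2)$ acts on $f$ by the sign character. So $f^2$ descends to $X_1(9)$, which shows that $F\equiv f$ has weight $4$ modulo $2$. The reduction of $Fg$ thus has poles of order at most $5$. Since $s(8)\equiv1+\zeta\not\equiv0$, it has a non-zero residue.

The diamond operators permute the three supersingular points cyclically. The two residue vectors in the lemma are non-zero eigenvectors for $\chi$ and $\chi^2$. So the three terms of the sum are equal and non-zero.
\end{proof}

\subsection{Primes of good reduction}
Let $X$ lie between $X_1(N)$ and $X_0(N)$, with the model over $\Q$ in which $\infty$ is rational. Let $p\nmid N$. Let $f,g$ be eigenforms, and let $\chi$ be the product of their characters. The operator $U^2-\chi(p)$ kills residues, so the class
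\[
\xi=(U^2-\chi(p))[Fg]
\]
lies in $H^1_\dR(X)\subset H^1_\dR(W)$. Let $V_f\subset H^1_{\text{\'et}}(X_{\overline\Q},\overline\Q_p)$ be the representation attached to $f$. Let $L\subset V_f\otimes V_g$ be the smallest subrepresentation whose de Rham module contains $f\otimes g$.

Call an eigenform $h$ \emph{admissible} if, for every abelian variety $A/\Q$, every Galois map $V_pA\to L^\vee\otimes V_h$ kills the Kummer image of $A(\Q)$. This holds if $V_g$ is a twist of $V_f$, while $h$ has no CM and is not a twist of $f$. Indeed, $L^\vee\otimes V_h$ is then irreducible by \cite{Ri} and Goursat's lemma. It has more than two distinct Hodge--Tate weights, so every such map is zero.

The next lemma is a consequence of the $p$-adic Abel--Jacobi formula of Darmon and Rotger \cite{DR}. We repeat their argument, since we need $p=2$ and $p=3$. We assume that the Hecke polynomials of $f$ and $g$ at $p$ have distinct roots, as they do in our examples.

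\begin{lem}\label{lem:DR}
If $\kappa(X)=0$ and $h$ is admissible, then the $h$-component of $\xi$ is zero.
\end{lem}

\begin{proof}
Let $\delta,i_1,i_2\colon X\to X^2$ be the diagonal and the two axes through $\infty$. Let $\mathcal M$ be $H^2$ of the mapping fibre of $\delta^*-i_1^*-i_2^*$. It is an extension of a subspace of $H^2(X^2)$ containing $L$ by $H^1(X)$. Over $L$, its class is the image of the Abel--Jacobi class of $\Delta_{GKS}(X,\infty)$; compare \cite{DRS}.

By (F1), a multiple of this cycle is algebraically trivial. So its class comes from a rational point of an abelian variety over $\Q$, namely a Weil restriction of a Jacobian. By admissibility, the extension of $L$ by the $h$-part of $H^1(X)$ splits.

We apply the crystalline comparison theorem \cite{Bei}. Let $[f\boxtimes g]\in\mathrm{Fil}^2\mathcal M_\dR$ be the class of the $2$-form $f\boxtimes g$. As $\mathrm{Fil}^2H^1_\dR(X)=0$, its image in the split extension lies in the section. Let $\alpha,\alpha'$ and $\beta,\beta'$ be the roots of the two Hecke polynomials. Put $T=\phi^*/p^2$, and let $P(T)=\prod(1-\alpha\beta T)$, the product over the four choices of roots. Then $P(T)$ kills $L_\dR$. So $P(T)[f\boxtimes g]$ lies in $H^1_\dR(X)$ and has zero $h$-component.

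We compute this class on $W$. Let $G$ be the function attached to $g$ as $F$ is to $f$. Put $f_\alpha=f-\alpha'Vf$ and $g_\beta=g-\beta'Vg$. Then $\alpha Vf_\alpha=f_\alpha-dF$ and $\beta Vg_\beta=g_\beta-dG$. In the mapping fibre, up to one overall sign, $[dF\boxtimes b]=[Fb]$ and $[a\boxtimes dG]=-[Ga]$. Moreover $[F\cdot Vb]=[G\cdot Va]=0$, because $U$ kills these forms. Hence
\[
(1-\alpha\beta T)[f_\alpha\boxtimes g_\beta]=[dF\boxtimes g_\beta]+[\alpha Vf_\alpha\boxtimes dG]=[Fg].
\]
Expand $f=(\alpha f_\alpha-\alpha'f_{\alpha'})/(\alpha-\alpha')$, and similarly $g$. This gives
\[
P(T)[f\boxtimes g]=(1-\alpha\alpha'\beta\beta'T^2)[Fg].
\]
The operator on the right is invertible on $H^1_\dR(X)$, by the Weil bounds. Applying $U^2-\chi(p)$ proves the lemma.
\end{proof}

The class $\xi$ is bilinear in $f$ and $g$. In the next lemma they need not be eigenforms. Put $m=1$ for odd $p$, and $m=2$ for $p=2$.

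\begin{lem}\label{lem:test}
Suppose $f,g$ are integral and $\xi$ has zero component at every $h$ that is ordinary at $p$. Then
\[
D=\sum_n\bigl(s(p^{m+2}n)-\chi(p)s(p^mn)\bigr)q^n
\]
is congruent to a linear combination of non-ordinary weight $2$ cusp forms on $X$ of character $\chi$.
\end{lem}

\begin{proof}
For odd $p$ we have $F\equiv\theta^{p-2}f$, of weight $p(p-1)$. For $p=2$ we have $F\equiv f-VUf$, of weight $4$. So the reduction of $Fg$ has poles of order at most $p^m$. Hence the reduction of $D=(U^2-\chi(p))U^m(Fg)$ is holomorphic.

By hypothesis, $\Pi(U)D$ is exact for a monic polynomial $\Pi$ whose roots are non-units. Powers of $U$ tend to zero on an exact form. So the reduction of $D$ is killed by a power of $U\equiv T_p$, which gives the claim.
\end{proof}

\begin{prop}\label{prop:good}
We have $\kappa\ne0$ for $X_8$, and for $X_0(N)$ with $N\in\{81,125,169,343\}$.
\end{prop}

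\begin{proof}
In each case we assume $\kappa=0$ and contradict Lemma \ref{lem:test}.

\emph{Level $81$, with $p=5$.} Take $f=f_{27}(z)$ and $g=f_{27}(3z)$. The newforms of level $81$ have no CM and have $a_5=\pm\sqrt3$, so they are admissible and ordinary. The non-ordinary forms $f,g$ have $a_2=0$. But $s(250)\equiv1$ and $s(10)\equiv2$.

\emph{Level $343$, with $p=3$.} Take $f=f_{49}(z)$ and $g=f_{49}(7z)$. The eigenforms without CM are admissible. They are also ordinary, since they form three Galois orbits on which $a_3$ has norm $49$, $49$ and $-232$. The remaining forms have CM by $\Q(\sqrt{-7})$, so they are non-ordinary and have $a_{12}=0$. But $s(324)\equiv1$ and $s(36)\equiv2$.

\emph{Levels $125$ and $169$, with $p=2$ and $p=3$ respectively.} At these levels every eigenform is ordinary and has no CM. Let $\psi$ be the quadratic character of conductor $5$ or $13$. We use a newform $u$ for which $u\otimes\psi$ is a Galois conjugate of $u$, and both have $w_N$-sign $-1$. Its coefficients are
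\begin{align*}
N=125:&\quad a_2^2=4+\sqrt5,\quad a_3=\epsilon a_2,\quad a_7=-\epsilon^2a_2,\quad\text{where }\epsilon=(1-\sqrt5)/2;\\
N=169:&\quad a_2=-a_5=\sqrt3,\quad a_3=2,\quad a_7=a_{11}=0,\quad a_{17}=3,\quad a_{23}=6 .
\end{align*}
Take the integral forms $f=(u+u\otimes\psi)/2$ and $g=(u-u\otimes\psi)/(2a_2)$.

By Lemma \ref{lem:DR}, $\xi$ can have components only at $u$ and $u\otimes\psi$. These vanish too, because $Fg$ is $w_N$-invariant. So $D\equiv0$. But for $N=125$ we have $s(16)\equiv a_9a_7/a_2\equiv1$ and $s(4)\equiv\epsilon$. For $N=169$ we have $s(6)\equiv0$ and $s(54)\equiv(a_4a_{50}+a_{49}a_5)/a_2\equiv2$.

\emph{The curve $X_8$, with $p=3$.} Its group is conjugate to $\Gamma_0(32)\cap\Gamma_1(16)$. Take
\[
f=f_{32}=q-2q^5-3q^9+6q^{13}+2q^{17}-q^{25}+\cdots,
\]
and let $g$ be the newform of level $16$ with $a_2=a_5=-a_{11}=-1-\mathrm i$ and $a_3=a_{13}=-1+\mathrm i$. It has no CM, and $\chi(3)=-\mathrm i$. The forms of character $\chi$ on $X_8$ are spanned by $g(z)$ and $g(2z)$, and they are ordinary.

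We have $L^\vee\otimes V_g=V_f^\vee\oplus(V_f^\vee\otimes\mathrm{Ad}^0V_g)$. The second summand is irreducible with four distinct Hodge--Tate weights. The first is the Tate module of the elliptic curve $X_0(32)$, which has rank $0$. So $g$ is admissible, by Faltings' isogeny theorem, and $D\equiv0$. But $s(3)\equiv1$ and $s(27)\equiv2+2\mathrm i$, so $s(27)-\chi(3)s(3)\equiv2$.
\end{proof}

\section{Non-triviality of the two cycles: proofs of the main theorems}\label{sec:proof}

\subsection{The three exceptional curves}

\begin{prop}\label{prop:van}
The curves $X_7$, $X_0(54)$ and $X_0(72)$ satisfy the hypothesis of \textup{(F3)}.
\end{prop}

\begin{proof}
The first two curves have genus $4$. We show that $(\Z/3)^2$ acts on their holomorphic forms by $\chi_1^{\pm1},\chi_2^{\pm1}$, with $\chi_1,\chi_2$ independent. Each of these characters then occurs twice in $H^1$, so $\bigwedge^3H^1$ has no invariants.

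On $X_7$ use the diamond operators and $A_3\subset\SL_2(\F_2)$. The forms of trivial character are the two copies of $f_{14}$ at level $28$, and they span the standard representation of $\SL_2(\F_2)$. Each cubic character has a line of forms, on which $A_3$ acts trivially.

On $X_0(54)$ use $u\colon z\mapsto z+\frac13$ and $w_{54}uw_{54}$. Let $\rho=e^{2\pi \mathrm i/3}$. They act on $f_{27}(z)$ and $f_{27}(2z)$ by $(\rho,\rho^2)$ and $(\rho^2,\rho)$. The two newforms are twists of each other by $\chi_{-3}$ and have the same Fricke sign. So their span carries $(\rho,\rho)$ and $(\rho^2,\rho^2)$.

For $X_0(72)$, write $H^1=H'\oplus H''$. Here $H'$ belongs to $f_{24}(z),f_{24}(3z),f_{72}$, and $H''$ belongs to $f_{36}(z),f_{36}(2z)$. Let $u\colon z\mapsto z+\frac12$. The automorphism $(uw_8)^2$ acts by $1$ on $H'$ and by $-1$ on $H''$. So an invariant lies in $\bigwedge^3H'\oplus(H'\otimes\bigwedge^2H'')$. On the first summand $u=-1$. The Galois group $A_4$ of $X_0(72)$ over $X_0(8)$ acts on $H'$ by copies of its three-dimensional irreducible representation, and on $H''$ by characters. So its Klein subgroup has no invariants in the second summand.
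\end{proof}

\subsection{Proofs of Theorems \ref{thm:X0} and \ref{thm:XN}}

\begin{proof}[Proof of Theorem \ref{thm:X0}]
For rational, elliptic and hyperelliptic curves, both cycles are torsion for a suitable base point \cite{GS}. With Proposition \ref{prop:van}, this covers $N\in\E$.

By (F1) and (F2), it remains to prove $\kappa(X_0(N))\neq0$ when $N\notin\E$ and every proper divisor of $N$ lies in $\E$. We consider the factorizations $N=Mp$ with $p$ an odd prime not dividing $M$.

Suppose there is no such factorization. Then $N=p^2$ with $p\ge11$ a prime in $\E$, or
\[
N\in\{64,81,98,100,108,125,144,343\}.
\]
The curve $X_0(64)$ is the Fermat quartic, treated in \cite{Bl}. The other levels are covered by Propositions \ref{prop:square} and \ref{prop:good}.

Suppose some factorization has $g(M)\ge1$. Then Proposition \ref{prop:pos} applies whenever $g(N)\ge6$. The levels of this kind with $g(N)\le5$ are $42$, $51$, $55$ and $57$. For $51$ and $57$ the proposition still applies with $p=3$, because the elliptic points of $X_0(17)$ and $X_0(19)$ are supersingular there. The levels $42$ and $55$ are in Proposition \ref{prop:table}.

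Finally, suppose every factorization has $g(M)=0$, so that $M\le10$ or $M\in\{12,13,16,18,25\}$. Running through these values shows that $N$ is prime or is one of
\begin{gather*}
34,\ 38,\ 44,\ 45,\ 52,\ 56,\ 58,\ 62,\ 63,\ 65,\ 74,\ 75,\\
80,\ 82,\ 91,\ 92,\ 94,\ 99,\ 117,\ 118,\ 142,\ 175 .
\end{gather*}
The level $75$ is in Proposition \ref{prop:square}. All the others are in Propositions \ref{prop:zero} and \ref{prop:table}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:XN}]
For $N\le6$ the curve $X_N$ has genus at most $1$, and $N=7$ is covered by Proposition \ref{prop:van}.

Let $N\ge8$. Since $X_N$ covers $X_0(4N)$, Theorem \ref{thm:X0} and (F2) give $\kappa(X_N)\ne0$ unless $N\in\{8,9,10,12,18\}$. The curves $X_8$ and $X_9$ are treated in Propositions \ref{prop:good} and \ref{prop:square}, and $X_{18}$ covers $X_9$. The curve $X_{10}$ covers $X_1(20)$, and $X_{12}$ covers $X^*$, so Propositions \ref{prop:20} and \ref{prop:table} apply to them. The statement for $\Delta_{GKS}$ follows from (F1).
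\end{proof}

\begin{thebibliography}{KLQY}

\bibitem[Bei]{Bei} A. Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013), 1--51.

\bibitem[Bes]{Bes} A. Besser, \emph{Syntomic regulators and $p$-adic integration II: $K_2$ of curves}, Israel J. Math. 120 (2000), 335--359.

\bibitem[Bl]{Bl} S. Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. 350 (1984), 94--108.

\bibitem[Ce]{Ce} G. Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$ in its Jacobian}, Ann. of Math. 117 (1983), 285--291.

\bibitem[Co96]{Co96} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996), 215--241.

\bibitem[Co03]{Co03} R. Coleman, \emph{Stable maps of curves}, Doc. Math., Extra Vol. Kato (2003), 217--225.

\bibitem[CI]{CI} R. Coleman and A. Iovita, \emph{The Frobenius and monodromy operators for curves and abelian varieties}, Duke Math. J. 97 (1999), 171--215.

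\bibitem[CP]{CP} A. Collino and G. P. Pirola, \emph{The Griffiths infinitesimal invariant for a curve in its Jacobian}, Duke Math. J. 78 (1995), 59--88.

\bibitem[DR]{DR} H. Darmon and V. Rotger, \emph{Diagonal cycles and Euler systems I: a $p$-adic Gross--Zagier formula}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 779--832.

\bibitem[DRS]{DRS} H. Darmon, V. Rotger and I. Sols, \emph{Iterated integrals, diagonal cycles and rational points on elliptic curves}, Publ. Math. Besan\c con (2012/2), 19--46.

\bibitem[DeRa]{DeRa} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. 349 (1973), 143--316.

\bibitem[dS]{dS} E. de Shalit, \emph{Kronecker's polynomial, supersingular elliptic curves, and $p$-adic periods of modular curves}, Contemp. Math. 165 (1994), 135--148.

\bibitem[EP]{EP} B. Edixhoven and P. Parent, \emph{Semistable reduction of modular curves associated with maximal subgroups in prime level}, Doc. Math. 26 (2021), 231--269.

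\bibitem[GK]{GK} B. Gross and S. Kudla, \emph{Heights and the central critical values of triple product $L$-functions}, Compositio Math. 81 (1992), 143--209.

\bibitem[GS]{GS} B. Gross and C. Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier 45 (1995), 649--679.

\bibitem[Gr]{Gr} J. Grube, \emph{The Ceresa cycle on $X_0^+(p)$}, arXiv:2611.24868.

\bibitem[KM]{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, 1985.

\bibitem[KLQY]{KLQY} M. Kerr, W. Li, C. Qiu and T. Yang, \emph{Non-vanishing of Ceresa and Gross--Kudla--Schoen cycles associated to modular curves}, arXiv:2407.20998.

\bibitem[LS]{LS} J. Laga and A. Shnidman, \emph{Vanishing criteria for Ceresa cycles}, arXiv:2406.03891.

\bibitem[LMF]{LMFDB} The LMFDB Collaboration, \emph{The $L$-functions and modular forms database}, www.lmfdb.org.

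\bibitem[LR]{LR} E. Lupoian and J. Rawson, \emph{Ceresa cycles of $X_0(N)$}, arXiv:2501.14060.

\bibitem[Ogg]{Ogg} A. Ogg, \emph{Hyperelliptic modular curves}, Bull. Soc. Math. France 102 (1974), 449--462.

\bibitem[Qiu]{Qiu} C. Qiu, \emph{Finiteness properties for Shimura curves and modified diagonal cycles}, arXiv:2310.20600.

\bibitem[QZ]{QZ} C. Qiu and W. Zhang, \emph{Vanishing results in Chow groups for the modified diagonal cycles}, arXiv:2209.09736.

\bibitem[Ri]{Ri} K. Ribet, \emph{On $\ell$-adic representations attached to modular forms II}, Glasgow Math. J. 27 (1985), 185--194.

\bibitem[Se]{Se} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996), 281--299.

\bibitem[SS]{SS} A. Shnidman and N. Sweeting, \emph{Nonvanishing of modified diagonal classes via semistable reduction}, arXiv:2612.00336.

\bibitem[vdP]{vdP} M. van der Put, \emph{The cohomology of Monsky and Washnitzer}, M\'em. Soc. Math. France 23 (1986), 33--59.

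\bibitem[Zh]{Zh} S.-W. Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010), 1--73.

\end{thebibliography}
\end{document}
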